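\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Global well-posedness of the Euler and Navier--Stokes equations with a fractional transport noise}
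\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a stationary Gaussian transport noise on the torus $\mathbb T^d$, $d\ge2$, for which, almost surely, the incompressible Euler equations have a unique global mild solution from every initial datum of finite energy. The solution is smooth in space at all positive times. The same noise works for the Navier--Stokes equations with any viscosity. It is an infinite-dimensional fractional Ornstein--Uhlenbeck process with Hurst parameter $H<\frac14$, it can be taken arbitrarily weak, and the solution is the limit of the Leray solutions driven by its finite-dimensional truncations. The proof rests on a new effect of the pressure: every isotropic linear dissipation, including hyperviscosity of any order, is an effective limit of fast energy-conserving transport.
\end{abstract}
{\it Keywords.} regularisation by noise, Euler equations, transport noise, fractional Ornstein--Uhlenbeck process, multi-scale dynamics, L\'evy area

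\tableofcontents

\section{Introduction}

Transport noise describes the action of fast unresolved motions on a fluid, and it has been derived from two-scale models in \cite{FP22,DP24}. Li and Sobczak \cite{LS26} extended this derivation to fractional noise. They studied, on $\mathbb T^3$, the slow/fast system
\begin{equation}\label{sf}
\begin{aligned}
\partial_tu^\epsilon&=\nu\Delta u^\epsilon-\Pi[(u^\epsilon\cdot\nabla)u^\epsilon]-\epsilon^{H-1}\Pi[(w^\epsilon\cdot\nabla)u^\epsilon],\\
dw^\epsilon&=-\epsilon^{-1}Mw^\epsilon\,dt+\epsilon^{-H}Q^{1/2}dB^H,
\end{aligned}
\end{equation}
where $\Pi$ is the Leray projection and $B^H$ is a cylindrical fractional Brownian motion. For $H>\frac13$, with $M$ bounded and $Q$ of trace class, they obtained convergence along a subsequence to a rough path solution of the Navier--Stokes equations with fractional transport noise. A fully coupled system is treated in \cite{LT26}. Subsequences appear because the limit is not known to be unique or regular. This leads back to a central question of the subject since \cite{FGP10}: can a transport noise make the three-dimensional fluid equations well-posed?

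In this work we show that a fractional one can, even without viscosity. We consider
\begin{equation}\label{main}
\partial_tu=\nu\Delta u-\Pi[(u\cdot\nabla)u]-\Pi[(w\cdot\nabla)u],\qquad \nu\ge0,
\end{equation}
on $\mathbb T^d$, $d\ge2$. Our principal example of $w$ is the stationary solution, understood componentwise, of
\begin{equation}\label{fou}
dw=-Mw\,dt+Q^{1/2}dB^H,\qquad H\in(0,\tfrac14).
\end{equation}
As in \cite{LS26}, $M$ and $Q$ are commuting non-negative self-adjoint operators on a Sobolev space $H^\sigma$. Here they are unbounded, so that $w$ contains infinitely many time scales. Like the derivative of a spatially smooth fractional Brownian motion, $w$ will be the time derivative of a H\"older path of smooth divergence-free fields.

Without noise, weak solutions of the Euler equations are not unique \cite{DS09}, and constructions of blow-up from smooth data have recently appeared, see \cite{ABC26}. Non-uniqueness persists under smooth Brownian transport noise \cite{HLP24}. Most positive results in three dimensions use the scaling limit of Galeati \cite{Gal20}, in which a small-scale Brownian transport noise creates an eddy viscosity. Flandoli and Luo \cite{FL21} applied it to the vorticity equation. For the velocity equation, the strongest result we know is due to Agresti \cite{Agr26}: for $\nu>0$, given a ball in $H^\gamma$, $\gamma>\frac12$, and $\delta>0$, there is a Brownian transport noise for which each solution starting in that ball is global with probability at least $1-\delta$. Jiao and Romito \cite{JR26} delay blow-up with high probability, also for the Euler equations, by inserting fractional Laplacians into the noise. Blow-up can be excluded almost surely by a superlinear noise \cite{BMX25}, which is not of transport type. In two dimensions, rough transport noise gives uniqueness beyond the Yudovich class \cite{CM23}.

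An eddy viscosity leaves the three-dimensional equations supercritical. This is why the noise in \cite{FL21,Agr26} depends on the size of the data, and why the conclusion may fail with positive probability. To treat all data with probability one, we produce an effective dissipation of higher order. Put $L_\xi=\Pi[(\xi\cdot\nabla)\,\cdot\,]$. For $H<\frac14$ the L\'evy area of fractional Brownian motion diverges \cite{CQ02}. Hairer \cite{Hai24} showed, for ordinary differential equations and mollified noise, that after a suitable reduction of the amplitude only a Brownian noise along the Lie brackets survives. In \eqref{sf} this amounts to replacing $\epsilon^{H-1}$ by $\epsilon^{-3/4}$. Now two parallel shear flows $\xi,\tilde\xi$ commute, but $L_\xi$ and $L_{\tilde\xi}$ do not, because of the pressure. Their commutator is Arnold's curvature operator \cite{Arn66}. Our main observation is that its size on finitely many Fourier modes can be prescribed by choosing the shear profiles.

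\medskip
{\bf Main Results.}

Let $\HH$ and $H^r$ denote the $L^2$ and Sobolev spaces of mean-zero divergence-free fields, with norms $\|\cdot\|$ and $\|\cdot\|_r$. We fix $m=d+1$ and $\sigma>\max(3,d/2)$. The time dependence of the noise is given by a scalar process, about which we assume the following throughout.

\begin{assumption}\label{ass}
The process $y_t=\int g(t-r)\,dW_r$ has continuous paths, where $W$ is a two-sided Wiener process and $g\in L^2(\R)\setminus\{0\}$ vanishes on $(-\infty,0)$. For some $h\in(0,\frac14)$,
\[
|g(t)|\lesssim t^{h-3/2}\quad(t\ge1),\qquad \int g(t)\,dt=0 .
\]
\end{assumption}

The stationary fractional Ornstein--Uhlenbeck (fOU) process with $H<\frac14$ satisfies this with $h=H$. For every $H\in(0,1)$, so does a linear combination of two fOU processes; see Section~\ref{sec:examples}.

A \emph{layer} is a finite sum $\sum_j\xi_j\,\bar y^j(c_jt)$, where the $\xi_j\in\HH$ are trigonometric polynomials, $c_j\ge1$, and the $\bar y^j$ are independent copies of $y$. A layer is continuous in time and smooth in space, so transport by it has its classical meaning. A \emph{damping} is a Fourier multiplier $A$ with symbol $\lambda(|k|)$, where $\lambda:(0,\infty)\to[0,\infty)$ is an arbitrary function.

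\begin{definition}
A pair of measurable processes $(u,F)$ on a time interval is \emph{admissible} if $u$ is adapted and weakly continuous in $\HH$, $\|u_t\|\le1$ and $\|F_t\|_{-m}\le1$. The filtration may be any one, possibly on an extension of the probability space, for which the time-rescaled Wiener processes driving the layers are adapted and have increments independent of the past.
\end{definition}

After division by a constant, this covers adapted weak solutions of bounded energy of the fluid equations, with
\[
F=\NN_\nu(u):=\nu\Delta u-\Pi\operatorname{div}(u\otimes u).
\]
The first result says that every damping is an effective limit of fast transport.

\begin{atheorem}\label{thm:A}
For every damping $A$ there are layers $v^n$ with the following property. If $(u^n,F^n)$ are admissible on $[0,T]$ and $\partial_tu^n+L_{v^n}u^n=F^n$, then
\[
\sup_{t\le T}\Big\|u^n_t-e^{-tA}u^n_0-\int_0^te^{-(t-r)A}F^n_r\,dr\Big\|_{-m-1}\longrightarrow0\quad\text{in probability.}
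\]
\end{atheorem}

We then superpose infinitely many layers to obtain one noise $w=\sum_nw^n$ whose transport equation is infinitely smoothing. We write $w^{\le n}$ for the partial sums.

\begin{atheorem}\label{thm:B}
For every integer $n_0\ge1$ there are independent layers $(w^n)_{n\ge n_0}$, all of whose fields $\xi_j$ are pairwise orthogonal in $H^\sigma$, and random operators $S(t,s)$, $0\le s\le t$, such that the following hold.
\begin{itemize}
\item[(i)] The series $Z_t=\sum_n\int_0^tw^n_s\,ds$ converges almost surely in $C^\alpha([0,T];H^r)$ for all $\alpha<h$, $r$ and $T$. As $n_0\to\infty$, $Z\to0$ in probability in each of these spaces.
\item[(ii)] The operator $S(t,s)$ depends only on the layers restricted to $[s,t]$. Almost surely, $S$ is a strongly continuous evolution family of contractions on $\HH$, and for all $r,\kappa,T>0$ there is a finite random constant $C$ with
\begin{equation}\label{smoothing}
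\|S(t,s)\|_{\LL(H^{-r},H^r)}\le C(t-s)^{-\kappa},\qquad 0\le s<t\le T.
\end{equation}
\item[(iii)] If $(u^n,F^n)$ are admissible on $[s,T]$ and $\partial_tu^n+L_{w^{\le n}}u^n=F^n$, then
\[
e^{n/8}\sup_{s\le t\le T}(t-s)^{1/4}\Big\|u^n_t-S(t,s)u^n_s-\int_s^tS(t,r)F^n_r\,dr\Big\|_{-m-1}\longrightarrow0\quad\text{in probability.}
\]
\end{itemize}
\end{atheorem}

If $y$ is the fOU process, then $w$ solves \eqref{fou} with $M\xi_j=c_j\xi_j$ and $Q^{1/2}\xi_j=c_j^H\|\xi_j\|_\sigma\,\xi_j$, and with $M=I$, $Q=0$ on the orthogonal complement of the $\xi_j$.

Taking $F^n=0$ in (iii) shows that $S$ is the weak limit of the unitary propagators of the truncated noises. Thus $S$ is the propagator of $\partial_t+L_w$ in the sense of Wong and Zakai, with no term added to the equation. This motivates the notion of solution.

\begin{definition}
A \emph{mild solution} of \eqref{main} is a locally bounded measurable path $u:[0,\infty)\to\HH$ such that
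\begin{equation}\label{mild}
u_t=S(t,0)u_0+\int_0^tS(t,r)\,\NN_\nu(u_r)\,dr,\qquad t\ge0 .
\end{equation}
\end{definition}

No regularity beyond finite energy, no energy inequality and no adaptedness is required. Our main theorem is proved in Section~\ref{sec:main}.

\begin{atheorem}\label{thm:C}
Let $w$ be the noise of Theorem~\ref{thm:B}.
\begin{itemize}
\item[(i)] On a single event of probability one, \eqref{main} has exactly one mild solution for every $\nu\ge0$ and every $u_0\in\HH$. It satisfies
\[
u\in C([0,\infty);\HH)\cap C((0,\infty);C^\infty),\qquad \|u_t\|^2+2\nu\int_s^t\|u_r\|_1^2\,dr\le\|u_s\|^2\quad(s\le t),
\]
and $(u_0,\nu)\mapsto u$ is locally Lipschitz into $C([0,T];\HH)$. For every trigonometric polynomial $\phi\in\HH$ and every $t$,
\begin{equation}\label{weak}
\ip{u_t-u_0}{\phi}=\int_0^t\ip{\NN_\nu(u_r)}{\phi}\,dr+\sum_{n\ge n_0}\int_0^t\ip{u_r}{(w^n_r\cdot\nabla)\phi}\,dr .
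\end{equation}
\item[(ii)] Let $\nu_n\to\nu\ge0$, with $\nu_n\ge1/n$ for large $n$. Let $u^n$ be any adapted Leray solutions with viscosity $\nu_n$, noise $w^{\le n}$ and initial datum $u_0$. Then $u^n\to u$ in $L^2(0,T;\HH)$ in probability, for every $T$.
\item[(iii)] If $U$ is a smooth solution of $\partial_tU=\NN_\nu(U)$ on $[0,T]$ and $u_0=U_0$, then $u\to U$ in $C([0,T];\HH)$ in probability as $n_0\to\infty$.
\end{itemize}
\end{atheorem}

A Leray solution is here a weakly continuous distributional solution satisfying the energy inequality from time $0$. Adapted ones exist on an extension of the probability space by the usual Galerkin and compactness argument. By (ii), the whole sequence converges however the Leray solutions are chosen, and the Euler solution is selected by vanishing viscosity. By (iii), the noise is a small perturbation as long as the deterministic solution remains smooth.

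\section{Preliminaries}

We use the normalised measure on $\mathbb T^d=(\R/2\pi\mathbb Z)^d$ and the norms $\|u\|_r^2=\sum_k|k|^{2r}|\hat u(k)|^2$. For operators, $\|\cdot\|$ is the norm of $\LL(\HH)$. Let $P_K$ be the projection onto the frequencies $|k|\le K$, and $P_K^\perp=I-P_K$. If $\xi\in P_N\HH$, then $L_\xi$ is skew-symmetric, maps $P_K\HH$ into $P_{K+N}\HH$, and satisfies $\|L_\xi P_K\|\le K\|\xi\|_{L^\infty}$. Since $m>1+d/2$ and $m\ge2$,
\begin{equation}\label{lip}
\|\NN_\nu(u)-\NN_{\nu'}(u')\|_{-m}\lesssim(\nu+\|u\|+\|u'\|)\|u-u'\|+|\nu-\nu'|\,\|u'\| .
\end{equation}

\subsection{Gaussian processes}\label{sec:examples}

Let $H\in(0,1)$ and $c>0$. The stationary solution of $dy=-cy\,dt+dB^H$ is $y^{(c)}_t=\int_0^\infty ce^{-cs}(B^H_t-B^H_{t-s})\,ds$. By the Mandelbrot--Van Ness representation, it is a moving average with kernel
\[
g^{(c)}(t)=c_H\int_0^\infty ce^{-cs}\big(t_+^{H-1/2}-(t-s)_+^{H-1/2}\big)\,ds .
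\]
As $t\to\infty$, $g^{(c)}(t)=c_H(H-\frac12)c^{-1}t^{H-3/2}+O(t^{H-5/2})$. Moreover $c\int_0^tg^{(c)}=c_Ht^{H-1/2}-g^{(c)}(t)$. Hence $y^{(1)}$ satisfies Assumption~\ref{ass} when $H<\frac14$, and $y^{(1)}-2y^{(2)}$ satisfies it for every $H$.

We write $|\cdot|_p$ for the norm of $L^p(\Omega)$ and $\E_t$ for conditional expectation given the past at time $t$. We use two standard facts \cite{Nua06} about a random variable $\Phi$ in a fixed finite sum of Wiener chaoses of $(W^j)_{j\le J}$. Its norms $|\Phi|_p$, $2\le p<\infty$, are equivalent. By the Clark--Ocone formula, with $\mathcal D$ the Malliavin derivative,
\begin{equation}\label{poincare}
|\Phi-\E\Phi|_2^2\le\sum_j\int_\R|\mathcal D^j_r\Phi|_2^2\,dr,\qquad
|\E_0\Phi-\E\Phi|_2^2\le\sum_j\int_{-\infty}^0|\mathcal D^j_r\Phi|_2^2\,dr .
\end{equation}

\subsection{Damped transport equations}

Let $v$ be a continuous path in some $P_N\HH$ and let $A$ be a damping. The \emph{residual} of a pair $(u,F)$ on $[s,s']$ is
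\[
\RR[v,A]_t=u_t-u_s+\int_s^t\big(L_{v_r}u_r+Au_r-F_r\big)\,dr,
\]
defined one Fourier coefficient at a time. The equation $\partial_tu+L_vu+Au=F$ means that $\RR[v,A]=0$.

For $F=0$ and $u_s=f\in\HH$, Galerkin approximation gives a weakly continuous solution $S(t,s)f$. We write $S=S[v,A]$. Since $A\ge0$ commutes with derivatives, the usual energy estimates give
\begin{equation}\label{energy}
\begin{gathered}
\|S(t,s)f\|^2+2\int_s^t\|A^{1/2}S(r,s)f\|^2dr\le\|f\|^2,\\
\|S(t,s)f\|_{m+1}\le\exp\Big(C\int_s^t\|v_r\|_{C^{m+1}}dr\Big)\|f\|_{m+1},
\end{gathered}
\end{equation}
with $C$ independent of $A$. The same holds for the backward equation $\partial_r\psi=-L_v\psi+A\psi$. The duality argument in the next proof shows that bounded solutions are unique and that the backward solution with $\psi_t=\phi$ is $S(t,r)^*\phi$. So $S$ is an evolution family of contractions, and it acts on $H^{-m-1}$ by duality. Its Fourier matrix elements are locally Lipschitz in $(s,t)$, and
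\begin{equation}\label{trivial}
\|P_K(S(t,s)-I)\|\le(t-s)\Big(\|AP_K\|+K\sup_{[s,t]}\|v\|_{L^\infty}\Big).
\end{equation}

\begin{lemma}[stability]\label{lem:stab}
Let $u$ be weakly continuous on $[s,s']\subset[0,T]$, with $\|u\|\le1$ and $\|F\|_{-m}\le1$. Suppose $\|v_t\|_{C^{m+1}}\le V$ on $[0,T]$. Then for all $K\ge1$,
\[
\sup_t\Big\|u_t-S(t,s)u_s-\int_s^tS(t,r)F_r\,dr\Big\|_{-m-1}\le C(V,T)\Big(K^{-1}+\sup_t\|P_K\RR[v,A]_t\|\Big),
\]
where $C(V,T)$ does not depend on $A$.
\end{lemma}

\begin{proof}
Let $\|\phi\|_{m+1}\le1$ and let $\psi$ solve the backward equation with $\psi_t=\phi$, so that $\|\psi_r\|_{m+1}\le C$. The product rule gives
\begin{multline*}
\ip{u_t}{P_K\phi}-\ip{u_s}{P_K\psi_s}-\int_s^t\ip{F_r}{P_K\psi_r}\,dr\\
=\int_s^t\ip{u_r}{[L_{v_r},P_K]\psi_r}\,dr+\ip{\RR_t}{P_K\phi}-\int_s^t\ip{\RR_r}{P_K\partial_r\psi_r}\,dr .
\end{multline*}
Removing $P_K$ on the left costs $C/K$. Also $[L_v,P_K]\psi=P_K^\perp L_v\psi-L_vP_K^\perp\psi$ has norm at most $C/K$. Finally, Duhamel's formula for one Fourier coefficient yields
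\[
\int_s^t|\partial_r\hat\psi_r(k)|\,dr\le|\hat\phi(k)|+2\int_s^t|\widehat{L_{v_r}\psi_r}(k)|\,dr .
\]
Since $m>d/2$, summing over $k$ gives $\int_s^t\|\partial_r\psi_r\|\,dr\le C$.
\end{proof}

For an operator $U$ on $\HH$, put $[U]_K=\max(\|P_K^\perp U\|,\|UP_K^\perp\|)$.

\begin{lemma}\label{lem:contr}
Let $S=S[v,A]$, $P=P_K$, $\vartheta\in(0,1)$ and $\ell>0$. Restrict all times to $[0,T]$. Suppose that
\begin{equation}\label{grid}
\|P(S(t,s)-I)P\|\le\vartheta^4\qquad\text{for }s\in\ell\mathbb Z,\ 0\le t-s\le2\ell .
\end{equation}
\begin{itemize}
\item[(a)] If $0\le t-s\le\ell$, then $\|(S(t,s)-I)P\|$ and $\|P(S(t,s)-I)\|$ are at most $3\vartheta$.
\item[(b)] If $A\ge(\ell\vartheta^2)^{-1}P^\perp$ and $t-s\ge\ell$, then $[S(t,s)]_K\le4\vartheta$.
\end{itemize}
\end{lemma}

\begin{proof}
A contraction $U$ satisfies $\|U\phi-\phi\|^2\le2\ip{\phi-U\phi}{\phi}$. So both $\|(U-I)P\|^2$ and $\|P(U-I)\|^2$ are at most $2\|P(U-I)P\|$. Let $s_0$ be the largest grid point with $s_0\le s$. Since $S(t,s)-S(t,s_0)=S(t,s)(I-S(s,s_0))$, we get $\|P(S(t,s)-I)P\|\le\vartheta^4+\sqrt2\,\vartheta^2$ for $t-s\le\ell$. This gives (a).

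For (b), let $u_r=S(r,s)f$ with $\|f\|=1$. By \eqref{energy} there is $r\in[t-\ell,t]$ with $\|P^\perp u_r\|\le\vartheta$. Then $\|P^\perp u_t\|\le\|(S(t,r)-I)P\|+\|P^\perp u_r\|\le4\vartheta$. The adjoint is treated in the same way.
\end{proof}

\section{Averaging of a fast layer}

A \emph{system} $\Xi=(\xi_j,c_j)_{j\le J}$ consists of trigonometric polynomials $\xi_j\in\HH$ and rates $c_j\ge1$. With independent copies $\bar y^j$ of $y$, we set
\[
y^j_t=c_j^{3/4}\bar y^j(c_jt),\qquad v^\epsilon_t=\epsilon^{-3/4}\sum_j\xi_j\,y^j_{t/\epsilon},\qquad L_j=L_{\xi_j}.
\]
For $\epsilon\in(0,1)$, $v^\epsilon$ is a layer. The process $y^j$ satisfies Assumption~\ref{ass} with kernel $g_j(t)=c_j^{5/4}g(c_jt)$.

This section gives the version of Hairer's limit theorem \cite{Hai24} that we need. It involves unbounded operators, several time scales and approximate solutions, so we prove it directly. We first estimate the iterated integrals of the $y^j$, and then expand the equation on short time blocks. Constants in this section may depend on $\Xi$.

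\subsection{Iterated integrals of the fast process}

Let
\[
\Y^{j_1\dots j_k}_{s,t}=\int_{s<r_1<\dots<r_k<t}y^{j_1}_{r_1}\cdots y^{j_k}_{r_k}\,dr .
\]
We write $\Y^{(k)}_{s,t}\in(\R^J)^{\otimes k}$ for the $k$th level, $\Y_{s,t}$ for the full series, and $(\mathbf e_j)$ for the basis of $\R^J$. Define
\begin{equation}\label{beta}
\beta_{ij}=\frac12\Big|\int_0^\infty g_j(a)\,\Y^i_{0,a}\,da\Big|_2^2=\frac1{4\pi}\int_\R\frac{|\hat g_i(\omega)|^2|\hat g_j(\omega)|^2}{\omega^2}\,d\omega .
\end{equation}
The first integral converges by the first-level bound below. The second equality follows from Plancherel's theorem and $\int g_j=0$. For an earlier use of the Poincar\'e inequality to bound Gaussian iterated integrals, see \cite{GK24}.

\begin{lemma}\label{lem:sig}
For $T\ge1$, $k\ge1$ and $\kappa>0$,
\begin{gather*}
|\Y^{(1)}_{0,T}|_2\lesssim T^h,\quad|\Y^{(2)}_{0,T}|_2\lesssim T^{1/2},\quad|\Y^{(3)}_{0,T}|_2\lesssim T^{1/2+h},\quad|\Y^{(k)}_{0,T}|_2\lesssim T^{k/4+\kappa},\\
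|\E_0\Y^{(2)}_{0,T}|_2\lesssim T^{2h}.
\end{gather*}
As $T\to\infty$, in $L^2(\Omega)$,
\[
\frac1T\E_0\Y^{(4)}_{0,T}\to\sum_{i<j}\beta_{ij}[\mathbf e_i,\mathbf e_j]^{\otimes2},\qquad
\frac1T\E_0\big[\Y^{ij}_{0,T}\Y^{i'j'}_{0,T}\big]\to2\beta_{ij}\delta_{ii'}\delta_{jj'}\quad(i<j,\ i'<j').
\]
\end{lemma}

\begin{proof}
{\it Step 1: Moment bounds.} On intervals of length $a\le1$, level $k$ is $O(a^k)$ in $L^2$. For $T\ge1$ and fixed $j,k$, let $\Psi(t)$ be the $k$th level of $\mathbf 1_{[0,T]}(t)\,\Y_{0,t}\otimes\mathbf e_j\otimes\Y_{t,T}$. Since $\int g_j=0$,
\begin{equation}\label{mall}
\mathcal D^j_r\Y^{(k)}_{0,T}=\int\Psi(t)g_j(t-r)\,dt=\int_0^\infty g_j(a)\big(\Psi(r+a)-\Psi(r)\big)\,da .
\end{equation}
Put $\Psi_*=\sup_t|\Psi(t)|_2$ and $\varpi(a)=\sup_{0\le t\le T-a}|\Psi(t+a)-\Psi(t)|_2$. The set of $r$ for which exactly one of $r$, $r+a$ lies in $[0,T]$ has measure $2(a\wedge T)$. Also $\int|g_j(a)|(a\wedge T)^{1/2}da\lesssim T^h$. By Minkowski's inequality,
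\begin{equation}\label{var}
\|\mathcal D^j\Y^{(k)}_{0,T}\|_{L^2(\Omega\times\R)}\lesssim T^{1/2}\int_0^T|g_j(a)|\varpi(a)\,da+T^h\Psi_* .
\end{equation}
By Chen's relation, $\Psi(t')-\Psi(t)$ is the $k$th level of $\Y_{0,t}\otimes[\Y_{t,t'},\mathbf e_j]\otimes\Y_{t',T}$ for $0\le t\le t'\le T$. Using the bounds for the lower levels and equivalence of moments, we find successively
\[
\begin{array}{lll}
k=1:&\varpi=0,&\Psi_*=1,\\
k=2:&\varpi(a)\lesssim a^h,&\Psi_*\lesssim T^h,\\
k=3:&\varpi(a)\lesssim T^ha^h+a^{1/2},\quad&\Psi_*\lesssim T^{1/2}.
\end{array}
\]
Because $h<\frac14$, the integral $\int|g_j(a)|a^h\,da$ is finite. Odd levels are centred, and $\E\Y^{ij}_{0,T}=\frac12\delta_{ij}|\Y^i_{0,T}|_2^2=O(T^{2h})$. The first three bounds now follow from \eqref{poincare} and \eqref{var}.

For $k\ge4$, Chen's relation and induction on $k$ give
\[
|\Y^{(k)}_{0,T}|_2\le2|\Y^{(k)}_{0,T/2}|_2+CT^{k/4+\kappa}.
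\]
As $k/4+\kappa>1$, iteration proves the fourth bound.

{\it Step 2: Conditional expectations.} By \eqref{poincare} and the first expression in \eqref{mall},
\[
|\E_0\Y^{(k)}_{0,T}-\E\Y^{(k)}_{0,T}|_2^2\lesssim\max_j\Psi_*^2\int_0^\infty\Big(\int_r^{r+T}|g_j|\Big)^2dr\lesssim T^{2h}\max_j\Psi_*^2 .
\]
For $k=2$ this proves the fifth bound. For $k=4$ we have $\Psi_*\lesssim T^{1/2+h}$, so the difference is $O(T^{1/2+2h})=o(T)$ in $L^2$. By the shuffle identity, $\Y^{ij}\Y^{i'j'}$ is a sum of entries of $\Y^{(4)}$. It therefore suffices to prove the two limits with $\E$ in place of $\E_0$.

{\it Step 3: The mean of the fourth level.} Write $\mu(ijkl)=\E\Y^{ijkl}_{0,T}$, and use $\approx$ for equality up to $o(T)$. The $y^j$ are independent and symmetric, so $\mu$ vanishes unless every letter occurs an even number of times. This gives the second limit when $(i,j)\ne(i',j')$. Scalar stationary Gaussian processes are time reversible, so $\mu$ is unchanged when a word is reversed.

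By Step 1, the product of a first-level and a third-level entry has mean $\approx0$. In particular $\mu(iiii)\approx0$. For $i\ne j$ we use the shuffle identities
\[
\Y^i\Y^{jij}=\Y^{ijij}+2\Y^{jiij}+\Y^{jiji},\qquad\Y^i\Y^{ijj}=2\Y^{iijj}+\Y^{ijij}+\Y^{ijji},
\]
together with those obtained by exchanging $i$ and $j$. They give $\mu(jiij)\approx\mu(ijji)\approx-\mu(ijij)$ and $\mu(iijj)\approx0$. Since $(\Y^{ij})^2=2\Y^{ijij}+4\Y^{iijj}$, we conclude that
\[
\E\Y^{(4)}_{0,T}\approx\frac12\sum_{i<j}|\Y^{ij}_{0,T}|_2^2\,[\mathbf e_i,\mathbf e_j]^{\otimes2}.
\]

Given $y^i$, the variable $\Y^{ij}_{0,T}$ is a Wiener integral against $W^j$. Its integrand is the right-hand side of \eqref{mall} with $\Psi(t)=\mathbf 1_{[0,T]}(t)\Y^i_{0,t}$. The difference $\Psi(r+a)-\Psi(r)-\mathbf 1_{[0,T]}(r)\Y^i_{r,r+a}$ is $O((T+a)^h)$ in $L^2(\Omega)$, and it vanishes outside a set of $r$ of measure $2(a\wedge T)$. So the integrand equals $\mathbf 1_{[0,T]}(r)\int g_j(a)\Y^i_{r,r+a}\,da$ up to $O(T^{2h})$ in $L^2(\Omega\times\R)$. By stationarity, $|\Y^{ij}_{0,T}|_2^2\approx2\beta_{ij}T$.
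\end{proof}

\subsection{The effective equation}

The effective operator of $\Xi$ and the size of its fluctuations are
\[
D_\Xi=-\sum_{i<j}\beta_{ij}[L_i,L_j]^2,\qquad q(\Xi,K)=\sup_{\|u\|\le1}\sum_{i<j}\beta_{ij}\|P_K[L_i,L_j]u\|^2 .
\]
The operator $D_\Xi$ is symmetric on trigonometric polynomials, and $P_KD_\Xi=(D_\Xi P_K)^*$ is bounded on $\HH$.

\begin{proposition}\label{prop:avg}
Fix $\Xi$ and $K,T\ge1$. There are constants $K'\ge K$ and $C_*$, and finite random variables $\EE_\epsilon,\EE'_\epsilon$ depending only on the Wiener processes driving $v^\epsilon$, such that $\EE_\epsilon\to0$ in probability as $\epsilon\to0$ and the following holds.

Let $u$ be adapted and weakly continuous on $[s,s']\subset[0,T]$, with $\|u\|\le1$. Let $G$ have bounded measurable paths in $P_{K'}\HH$, and put
\[
\rho_t=P_{K'}\Big(u_t-u_s+\int_s^tL_{v^\epsilon_r}u_r\,dr\Big)-\int_s^tG_r\,dr .
\]
Then
\begin{equation}\label{avg}
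\sup_t\Big\|P_K\Big(u_t-u_s+\int_s^t(D_\Xi u_r-G_r)\,dr\Big)\Big\|\le\MM+\EE_\epsilon\big(1+\sup\|G\|\big)+\EE'_\epsilon\sup\|\rho\|,
\end{equation}
where the random variable $\MM$ depends on $u$ and satisfies
\begin{equation}\label{mart}
\E\MM^2\le8T\,q(\Xi,K)+o(1),\qquad\E\MM^4\le C_*(s'-s)^2 .
\end{equation}
The term $o(1)$ tends to zero with $\epsilon$, uniformly in $u,s,s'$.
\end{proposition}

It is essential later that $K'$ is finite and independent of $\epsilon$. Nothing is assumed about the evolution of $u$ at higher frequencies.

\begin{proof}
Let $\xi_j\in P_N\HH$ for all $j$, and set
\[
\gamma=\tfrac12\big(\tfrac14-h\big),\qquad\tau=\epsilon^\gamma,\qquad p=\lceil4/\gamma\rceil,\qquad K'=K+(p+4)N .
\]
We call a quantity \emph{negligible} if it is bounded, uniformly in time, by the last two terms of \eqref{avg} for suitable $\EE_\epsilon,\EE_\epsilon'$.

{\it Step 1: Rescaled iterated integrals.} Let $\X^{(k)}_{a,b}=\epsilon^{k/4}\Y^{(k)}_{a/\epsilon,b/\epsilon}$. For $b-a=\tau$, Lemma~\ref{lem:sig} gives
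\begin{equation}\label{block}
|\X^{(1)}_{a,b}|_2+|\X^{(3)}_{a,b}|_2+|\E_a\X^{(2)}_{a,b}|_2\lesssim\tau^2,\qquad|\X^{(2)}_{a,b}|_2\lesssim\tau^{1/2},\qquad|\X^{(4)}_{a,b}|_2\lesssim\tau^{8/9}.
\end{equation}
We claim that
\[
\Theta=\max_{1\le k\le p}\ \sup\big\{\tau^{-2k/9}|\X^{(k)}_{a,b}|:\ 0\le a\le b\le T,\ b-a\le\tau\big\}
\]
is bounded in probability. For $a,b\in\epsilon\mathbb Z$ with $b-a\le\tau$, every $L^{p'}$ norm of $\X^{(k)}_{a,b}$ is $O(\tau^{k/4}\epsilon^{-\kappa})$ for all $\kappa>0$. There are $O(\epsilon^{-2})$ such pairs, so the same bound holds for their maximum. Inside a cell of length $\epsilon$, $|\X^{(k)}|$ is at most the $k$th power of the integral of $\epsilon^{-3/4}\sum_j|y^j_{r/\epsilon}|$ over that cell. This integral is $O(\epsilon^{1/4})$ in every $L^{p'}$. Chen's relation proves the claim, since $2/9<1/4$.

{\it Step 2: Expansion on one block.} As for unbounded rough drivers \cite{BG17}, define
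\[
\sA^k_{a,b}=\sum\X^{j_1\dots j_k}_{a,b}L_{j_1}\cdots L_{j_k},\qquad\sA^0=I,\qquad\text{so that}\quad\partial_r\sA^k_{r,b}=-L_{v^\epsilon_r}\sA^{k-1}_{r,b}.
\]
Let $\phi\in P_{K+4N}\HH$ be a unit vector and $b-a\le\tau$. Testing against $\psi_r=\sum_{k=0}^p\sA^k_{r,b}\phi\in P_{K'}\HH$ gives
\begin{equation}\label{expand}
\begin{aligned}
\ip{u_b-u_a}{\phi}-\int_a^b\ip{G_r}{\phi}\,dr={}&\sum_{k=1}^p\ip{u_a}{\sA^k_{a,b}\phi}+\int_a^b\ip{u_r}{L_{v_r^\epsilon}\sA^p_{r,b}\phi}\,dr\\
&+\int_a^b\ip{G_r}{\psi_r-\phi}\,dr+\int_a^b\ip{d\rho_r}{\psi_r}.
\end{aligned}
\end{equation}
The three integrals on the right are negligible, even after summation over $O(1/\tau)$ disjoint intervals. Indeed, the first sums to at most $C\Theta\tau^{2p/9}\int_0^T\|v_r^\epsilon\|_{L^\infty}dr$, which is of order $\epsilon^{8/9-3/4}$ or smaller in probability. The second sums to at most $C\Theta\tau^{2/9}\sup\|G\|$. After integration by parts, the third is bounded by a finite random multiple of $\sup\|\rho\|$. In particular,
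\begin{equation}\label{osc}
\sup_{|b-a|\le\tau}\|P_{K+4N}(u_b-u_a)\|\quad\text{is negligible.}
\end{equation}

{\it Step 3: Summation.} Take $\phi\in P_K\HH$, cut $[s,t]$ at the points of $\tau\mathbb Z$, and add the identities \eqref{expand}. In the sum over $k$, the at most two incomplete blocks contribute $O(\Theta\tau^{2/9})$, and the levels $k\ge5$ contribute $O(\Theta\tau^{1/9})$. On a complete block $[a,b]$,
\[
\sA^2_{a,b}\phi=\sum_{i<j}\X^{ij}_{a,b}[L_i,L_j]\phi+O(|\X^{(1)}_{a,b}|^2).
\]
By \eqref{block} and Lemma~\ref{lem:sig}, the operators $\sA^1_{a,b}$, $\sA^3_{a,b}$ and $\E_a\sA^4_{a,b}+\tau D_\Xi$ on $P_K\HH$ are $o(\tau)$ in $L^2(\Omega)$. So are $|\X^{(1)}_{a,b}|^2$ and $\E_a\X^{(2)}_{a,b}$. Their contributions are negligible. What remains is $-\sum\tau\ip{u_a}{D_\Xi\phi}+\ip{\mathsf M_t}{\phi}$, where
\[
\ip{\mathsf M_t}{\phi}=\sum\Big\langle u_a,\ \sum_{i<j}\big(\X^{ij}_{a,b}-\E_a\X^{ij}_{a,b}\big)[L_i,L_j]\phi+\big(\sA^4_{a,b}-\E_a\sA^4_{a,b}\big)\phi\Big\rangle
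\]
and the sums run over the complete blocks in $[s,t]$. By \eqref{osc}, $\sum\tau\ip{u_a}{D_\Xi\phi}$ differs from $\int_s^t\ip{u_r}{D_\Xi\phi}dr$ by a negligible amount. This proves \eqref{avg} with $\MM=\sup_t\|\mathsf M_t\|$.

{\it Step 4: The martingale.} Since $u$ is adapted, $\mathsf M$ is a discrete martingale in $P_K\HH$. By the last limit in Lemma~\ref{lem:sig}, the second-level part of an increment has second moment at most $2\tau q(\Xi,K)+o(\tau)$. The fourth-level part has second moment $O(\tau^{16/9})=o(\tau)$. Doob's inequality gives the first bound in \eqref{mart}. There are at most $(s'-s)/\tau$ increments, each $O(\tau^{1/2})$ in $L^4$, so Burkholder's inequality gives the second.
\end{proof}

\section{Dissipation created by the pressure}

We now show that $D_\Xi$ can approximate any damping, with small fluctuations.

\begin{proposition}\label{prop:design}
Let $A$ be a damping, $K,N_0\ge1$ and $\delta>0$. There is a system $\Xi$ with
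\[
\|(D_\Xi-A)P_K\|<\delta,\qquad q(\Xi,K)<\delta ,
\]
whose fields are pairwise orthogonal in $H^\sigma$ and satisfy $P_{N_0}\xi_j=0$.
\end{proposition}

\begin{proof}
By \eqref{beta}, if $c_i=c_j$ then $\beta_{ij}$ equals a constant $\beta>0$ depending only on $g$. In general $|\Y^i_{0,a}|_2\le Cc_i^{h-1/4}a^h$ and $\int|g_j(a)|a^hda\le Cc_j^{1/4-h}$, with $C$ depending only on $g$. Hence
\begin{equation}\label{cross}
\beta_{ij}=\beta_{ji}\le C(c_j/c_i)^{1/2-2h}.
\end{equation}
The system will consist of pairs of shear flows, with a common rate inside each pair and widely separated rates for different pairs.

{\it Step 1: The commutator of two shears.} Let $e$ be a coordinate vector and $a\perp e$. Write $z=x\cdot e$, $\phi_e=\phi\cdot e$, and $k=k'+k_ee$ with $k'\perp e$. Take $\xi=f(z)a$ and $\tilde\xi=\chi(z)a$. The derivative $\partial_a=a\cdot\nabla$ commutes with $f$, $\chi$ and $\Pi$. For divergence-free $\phi$ and scalar $\pi$,
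\[
\Pi(f\phi)=f\phi-\nabla\Delta^{-1}(f'\phi_e),\qquad\Pi(\chi\nabla\pi)=-\Pi(\pi\chi'e).
\]
Therefore
\begin{equation}\label{comm}
\sC\phi:=[L_{\tilde\xi},L_\xi]\phi=\partial_a^2\,\Pi\Big[\big(\chi'\Delta^{-1}(f'\phi_e)-f'\Delta^{-1}(\chi'\phi_e)\big)e\Big].
\end{equation}
Choose real mean-zero profiles with
\[
f'(z)=\sum_{N_0<|l|\le R}\gamma_l\exp(ilz),\quad\gamma_l=\gamma_{-l}\in\R,\qquad\chi(z)=(2N)^{-1/2}\sum_{N<|n|\le2N}\exp(inz),
\]
where $N\ge N_0$. We complexify $\HH$ and write $\sC=\sum_n\sC^n$, where $\sC^n$ shifts frequencies by $ne$. Let $\phi=b\exp(ik\cdot x)$ with $b\cdot k=0$. If $k'=0$, then $b_e=0$ and $\sC\phi=0$. Otherwise the projection of $e$ onto $(k+ne)^\perp$ has length $|k'|/|k+ne|$, and \eqref{comm} gives
\[
\|\sC^n\phi\|=\frac{(a\cdot k)^2|b_e|\,|k'|}{|k+ne|}\,\Big|\sum_l\gamma_l\,(n-l)\hat\chi(n-l)\Big(\frac1{|k+le|^2}-\frac1{|k+(n-l)e|^2}\Big)\Big| .
\]
Put $\mathsf m(k)=\sum_l\gamma_l|k+le|^{-2}$, and let $N\to\infty$ with $f$ and $k$ fixed. For $N+R<|n|\le2N-R$,
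\[
\|\sC^n\phi\|=(2N)^{-1/2}\big((a\cdot k)^2|b_e|\,|k'|\,|\mathsf m(k)|+O(1/N)\big).
\]
At most $8R$ other terms are non-zero, and they are $O(N^{-1/2})$. Thus
\begin{equation}\label{limit}
\max_n\|\sC^n\phi\|\to0,\qquad\sum_n\|\sC^n\phi\|^2\to(a\cdot k)^4|k'|^2\,\mathsf m(k)^2|b_e|^2 .
\end{equation}

{\it Step 2: Prescribing the symbol.} The rational function $l\mapsto|k+le|^{-2}+|k-le|^{-2}$ depends only on $(|k'|,|k_e|)$, and its poles are $\pm k_e\pm i|k'|$. For distinct values of $(|k'|,|k_e|)$ with $k'\neq0$, these sets of poles are disjoint. The corresponding functions are therefore linearly independent, also as sequences indexed by the integers $l>N_0$. Consequently we can choose $R$ and $(\gamma_l)$ so that
\[
\mathsf m(k)=\big(\lambda(|k|)/\beta\big)^{1/2}|k'|^{-3}\qquad\text{for all }|k|\le K\text{ with }k'\ne0,
\]
where $\lambda$ is the symbol of $A$. The identity
\[
3|k'|^4=2^{1-d}\sum_{a\in\{\pm1\}^{d-1}}(a\cdot k')^4+2\sum_j(k'_j)^4
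\]
provides a finite set of vectors $a\perp e$ with $\sum_a(a\cdot k)^4=|k'|^4$. Summing \eqref{limit} over these $a$ and over the $d$ coordinate vectors $e$, we obtain
\begin{equation}\label{symbol}
\beta\sum_{e,a}\sum_n\|\sC^n\phi\|^2\to\lambda(|k|)\,|b|^2,\qquad|k|\le K .
\end{equation}

{\it Step 3: Translations and time scales.} Translating both profiles by $\theta$ replaces $\sC$ by the skew-symmetric operator $\sC_\theta=\sum_n\exp(in\theta)\sC^n$. Let $\theta$ run over $J_0>2(2N+R)$ equally spaced points of the circle. Then
\[
-\frac1{J_0}\sum_\theta\sC_\theta^2=\sum_n(\sC^n)^*\sC^n,\qquad
\frac1{J_0}\sum_\theta|\ip{u}{\sC_\theta\phi}|^2=\sum_n|\ip{u}{\sC^n\phi}|^2\le\|u\|^2\max_n\|\sC^n\phi\|^2 .
\]
The first operator is a Fourier multiplier with Hermitian symbol, so it is determined by its quadratic form on single modes.

Let $\Xi$ consist of the translated pairs $(J_0^{-1/2}\xi_\theta,\tilde\xi_\theta)$, one for each $(e,a,\theta)$. Give the rate $c^i$ to both members of the $i$th pair. Consider first the terms of $D_\Xi$ and $q$ whose two indices belong to the same pair. They do not depend on $c$. By \eqref{symbol} and \eqref{limit}, as $N\to\infty$ their contribution to $D_\Xi P_K$ tends to $AP_K$, and their contribution to $q(\Xi,K)$ tends to $0$. Fix $N$ large. By \eqref{cross}, the finitely many remaining terms tend to zero as $c\to\infty$. This gives both inequalities.

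{\it Step 4: Orthogonality.} Let $\max(3,d/2)<\sigma_0<\sigma$. Elements of $H^{\sigma_0}$ are multipliers on the Sobolev spaces of order at most $3$. So $D_\Xi P_K$ and $q(\Xi,K)$ depend continuously on the fields in $H^{\sigma_0}$. Let $\mathsf G$ be the Gram matrix of the fields in $H^\sigma$. Choose trigonometric polynomials $\zeta_j\in P^\perp_{N_1}\HH$ whose Gram matrix in $H^\sigma$ is $\|\mathsf G\|I-\mathsf G$. For large $N_1$ the fields $\xi_j+\zeta_j$ are pairwise orthogonal in $H^\sigma$. Since $\|\zeta_j\|_{\sigma_0}\lesssim N_1^{\sigma_0-\sigma}$, the two inequalities persist.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For each $n$, take $\Xi$ from Proposition~\ref{prop:design} with $K=n$ and $\delta=n^{-2}$. Apply Proposition~\ref{prop:avg} with $K=T=n$ and $G=P_{K'}F^n$, so that $\rho=0$ and $\|G\|\le(K')^m$. Let $v^n=v^\epsilon$, with $\epsilon$ so small that $\E\MM^2\le9/n$ and $\PP(\EE_\epsilon(1+(K')^m)>1/n)\le1/n$. On any fixed time interval, the residual of $(u^n,F^n)$ then satisfies $\sup\|P_n\RR[0,A]\|\to0$ in probability. Lemma~\ref{lem:stab} with $v=0$ concludes the proof.
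\end{proof}

\section{Construction of the noise and its propagator}

Each layer $w^n$ will imitate a damping $D_n=\Gamma_nP^\perp_{K_n}$. We compare the propagators
\[
S^n=S[w^{\le n},A_n],\qquad A_n=\sum_{j>n}D_j,\qquad n\ge n_0-1,
\]
in which the layers beyond $n$ are replaced by their dampings. Here $w^{\le n_0-1}=0$. The idea of homogenising infinitely many scales one at a time comes from Armstrong and Vicol \cite{AV25}. The argument below depends on the order of the choices: $\Gamma_{n+1}$ is fixed after the spatial structure of $w^n$, but before its time scale.

\subsection{The inductive choice of the layers}

\begin{proposition}\label{prop:ind}
There are independent layers $w^n$, with fields pairwise orthogonal in $H^\sigma$, strictly increasing integers $K_n$ with $K_{n_0}=n_0$ and $K_{n_0+1}=n_0+1$, constants $\Gamma_n>0$, and non-decreasing constants $V_n\ge1$, with the following properties. Put
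\[
\eta_n=V_n^{-2}e^{-K_{n+1}},\qquad\bar\eta_n=V_n^{-2}e^{-K_{n+2}} .
\]
For every $n\ge n_0$ there is an event $\Omega_n$ with $\PP(\Omega_n^c)\le3\cdot2^{-n}$ on which, for $0\le s\le t\le n$,
\begin{itemize}
\item[(a)] $\sum_{j<n}\|w^j_t\|_{C^{m+1}}\le V_n$;
\item[(b)] $\|P_{K_{n+1}}(S^n-S^{n-1})(t,s)P_{K_{n+1}}\|\le\eta_n$;
\item[(c)] $[S^i(t,s)]_{K_{n+1}}\le\bar\eta_n$ whenever $i\le n$ and $t-s\ge\bar\eta_n$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(d)] If $(u,F)$ is admissible on $[s,s']\subset[0,n]$ and $\RR[w^{\le n+1},0]=0$, then with probability at least $1-5\cdot2^{-n}$,
\[
\sup_t\Big\|u_t-S^{n-1}(t,s)u_s-\int_s^tS^{n-1}(t,r)F_r\,dr\Big\|_{-m-1}\le\eta_n .
\]
\item[(e)] The norm of $\int_0^\cdot w^n$ in $C^{hn/(n+1)}([0,n];H^n)$ has mean at most $2^{-n}$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $\Gamma_{n_0}=1$. At the beginning of stage $n$ we know $w^{\le n-1}$, the $K_j$ for $j\le n+1$ and the $\Gamma_j$ for $j\le n$. If $n>n_0$, the previous stage has also produced a number $\delta_{n-1}>0$ and a finite random variable $\EE'_{(n-1)}$. Write $P=P_{K_{n+1}}$ and $\mathsf d=\dim P\HH$. Steps 1--4 make the choices of stage $n$. Steps 5--7 verify the claims once all stages are complete.

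{\it Step 1: Accuracy.} Choose $V_n$, no smaller than $1$ or its predecessor, so that (a) fails with probability at most $2^{-n}$. Put $\vartheta=\eta_n/7$ and choose $\ell>0$ with
\begin{equation}\label{c1}
2\ell(\Gamma_n+K_{n+1}V_n)\le\vartheta^4/2 .
\end{equation}
With the constant of Lemma~\ref{lem:stab}, choose $\Lambda_n\ge K_{n+1}$ and $\delta_n>0$ so that
\begin{equation}\label{c2}
C(V_n,n)(\Lambda_n^{-1}+\delta_n)\le\frac{\vartheta^4}{2\mathsf d\,K_{n+1}^{m+1}},\qquad\PP\big(\EE'_{(n-1)}\delta_n>\delta_{n-1}/2\big)\le2^{-n}.
\end{equation}
The second condition is omitted for $n=n_0$. Put $p_n=2^{-n}/(\mathsf d(n/\ell+1))$.

{\it Step 2: Spatial structure.} Let $N_0$ exceed all frequencies of the earlier layers. Proposition~\ref{prop:design} gives a system $\Xi$ with
\[
n\|(D_\Xi-D_n)P_{\Lambda_n}\|\le\delta_n/6,\qquad8n\,q(\Xi,\Lambda_n)\le p_n\delta_n^2/72 .
\]
Its fields are orthogonal to each other and to all earlier fields. Let $K'$ and $C_*$ be given by Proposition~\ref{prop:avg} with $K=\Lambda_n$ and $T=n$. Choose an integer $K_{n+2}>K'$.

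{\it Step 3: The next damping.} Put $\bar\vartheta=\bar\eta_n/4$ and $\zeta=\bar\vartheta^4/(3\mathsf d)$. Choose $\bar\ell\in(0,\bar\eta_n]$ so small that
\begin{equation}\label{c3}
2\bar\ell\Big(\|D_\Xi P\|+\sum_{j\le n}\Gamma_j+K_{n+1}V_n\Big)\le\zeta,\qquad
\mathsf d\Big(\frac n{\bar\ell}+1\Big)\frac{C_*(2\bar\ell)^2}{\zeta^4}\le2^{-n-1}.
\end{equation}
Set $\Gamma_{n+1}=(\bar\ell\bar\vartheta^2)^{-1}$.

{\it Step 4: Time scale.} Put $\bar G=K_{n+2}^m+K_{n+2}V_n+\Gamma_{n+1}$. Choose $\epsilon$ so small that the first bound in \eqref{mart} implies $\PP(\MM>\delta_n/6)\le p_n$, and that
\begin{equation}\label{c4}
\EE_\epsilon(1+\bar G)\le\min(\delta_n/6,\zeta)
\end{equation}
fails with probability at most $2^{-n-1}$. By Lemma~\ref{lem:sig}, $\int_s^tv^\epsilon$ is $O(\epsilon^{1/4-h}|t-s|^h)$ in every $L^p(\Omega;H^n)$. By Kolmogorov's criterion we may therefore also require (e). Set $w^n=v^\epsilon$, driven by new independent Wiener processes, and $\EE'_{(n)}=\EE'_\epsilon$. Let $E_n$ be the event that (a) and \eqref{c4} hold.

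{\it Step 5: Removing one layer.} Let $(u,F)$ be admissible on a subinterval of $[0,n]$. Let $A$ be a damping with $\|AP_{K_{n+2}}\|\le\Gamma_{n+1}$; the dampings $0$, $D_{n+1}$ and $A_n$ qualify, whatever the later choices are. Apply Proposition~\ref{prop:avg} with
\[
G=P_{K'}\big(F-L_{w^{\le n-1}}u-Au\big),\qquad\rho=P_{K'}\RR[w^{\le n},A].
\]
On $E_n$ we have $\|G\|\le\bar G$. Replacing $D_\Xi$ by $D_n$ costs at most $\delta_n/6$. So on $E_n$, outside an event of probability at most $p_n$,
\begin{equation}\label{remove}
\sup\|P_{\Lambda_n}\RR[w^{\le n-1},A+D_n]\|\le\frac{\delta_n}2+\EE'_{(n)}\sup\|P_{K_{n+2}}\RR[w^{\le n},A]\| .
\end{equation}

{\it Step 6: Proof of (b) and (d).} Apply \eqref{remove} with $A=A_n$, $F=0$ and $u=S^n(\cdot,s)f$. Here $s$ runs over $\ell\mathbb Z\cap[0,n]$ and $f$ over an orthonormal basis of $P\HH$. The exceptional events have total probability at most $2^{-n}$. On $E_n$ and outside them, Lemma~\ref{lem:stab} and \eqref{c2} give
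\[
\|P(S^n-S^{n-1})(t,s)P\|\le\vartheta^4/2,\qquad s\in\ell\mathbb Z,\ 0\le s\le t\le n .
\]
Since $\|A_{n-1}P\|\le\Gamma_n$, \eqref{trivial} and \eqref{c1} now show that both $S^{n-1}$ and $S^n$ satisfy \eqref{grid}. By Lemma~\ref{lem:contr}(a), moving $s$ to the preceding grid point changes each of $S^{n-1}(t,s)P$ and $S^n(t,s)P$ by at most $3\vartheta$. Since $7\vartheta=\eta_n$, this proves (b).

For (d), apply \eqref{remove} at stage $n+1$ with $A=0$, and then at stage $n$ with $A=D_{n+1}$. We use $\Lambda_{n+1}\ge K_{n+2}$ and the second condition of \eqref{c2} at stage $n+1$. With probability at least $1-5\cdot2^{-n}$, the event $E_n$ holds and
\[
\sup\|P_{\Lambda_n}\RR[w^{\le n-1},D_n+D_{n+1}]\|\le\delta_n .
\]
Since $\Lambda_n\le K_{n+2}$, we have $D_n+D_{n+1}=A_{n-1}$ on $P_{\Lambda_n}\HH$. Lemma~\ref{lem:stab} and \eqref{c2} give (d).

{\it Step 7: Proof of (c).} For $i\le n$ we have $A_i\ge\Gamma_{n+1}P^\perp$. By Lemma~\ref{lem:contr}(b), it suffices to check \eqref{grid} for $S^i$ with the parameters $\bar\vartheta,\bar\ell$. For $i<n$ this follows from \eqref{trivial} and \eqref{c3}.

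For $i=n$, apply Proposition~\ref{prop:avg} as in Step 5 to $u=S^n(\cdot,s)f$ on $[s,(s+2\bar\ell)\wedge n]$, where $s\in\bar\ell\mathbb Z$ and $f$ is a basis vector of $P\HH$. Here $\rho=0$ and $PA_n=0$. So on $E_n$,
\[
\|P(u_t-f)\|\le2\bar\ell\big(\|D_\Xi P\|+K_{n+1}V_n\big)+\MM+\zeta\le2\zeta+\MM .
\]
By the fourth moment bound in \eqref{mart} and by \eqref{c3}, $\MM\le\zeta$ for all these $s$ and $f$, outside an event of probability at most $2^{-n-1}$. This gives \eqref{grid}. We take for $\Omega_n$ the event $E_n$ without the exceptional events in the proofs of (b) and (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Part (i) follows from (e). Fix $T\ge1$ and restrict all times to $[0,T]$. By the Borel--Cantelli lemma, almost surely there is $n_1\ge\max(n_0,T)$ such that $\Omega_n$ holds for all $n\ge n_1$. Below we take $n\ge n_1$. Note that $\bar\eta_n$ decreases, that $\bar\eta_n\le\eta_n\le e^{-n-1}$, and that $\sum_{j\ge n}\eta_j\le2\eta_n$.

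{\it Step 1: Convergence.} By (b) and (c),
\begin{equation}\label{cauchy}
\|(S^n-S^{n-1})(t,s)\|\le\eta_n+4\bar\eta_n\le5\eta_n\qquad\text{if }t-s\ge\bar\eta_n .
\end{equation}
So $S^n(t,s)$ converges in operator norm for all $s\le t$. The limit $S$ is an evolution family of contractions, and $S(t,s)$ depends only on the layers on $[s,t]$. Summing \eqref{cauchy} and (b), and using the bound $2$ when $t-s<\eta_n$, we get
\begin{equation}\label{rate}
\|(S-S^{n-1})(t,s)\|\le\frac{10T\eta_n}{t-s},\qquad\|P_{K_{n+1}}(S-S^{n-1})(t,s)P_{K_{n+1}}\|\le2\eta_n .
\end{equation}

{\it Step 2: Smoothing.} Write $S^\infty=S$. Let $K_{n+1}\le K\le K_{n+2}$ and $t-s\ge e^{-K}$, so that $t-s\ge\bar\eta_n$. By (c) and \eqref{cauchy}, $[S^i(t,s)]_K\le\bar\eta_n+10\eta_{n+1}\le11e^{-K}$ for every $i\le\infty$. For $t-s<e^{-K}$ we use the bound $1$. Hence
\begin{equation}\label{tail}
[S^i(t,s)]_K\le\frac{11Te^{-K}}{t-s},\qquad i\le\infty,\quad K\ge K_{n_1+1}.
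\end{equation}
It follows that $[S^i(t,s)]_K\le Ce^{-\kappa K}(t-s)^{-\kappa}$ for all $K\ge0$ and $\kappa\in(0,1]$, with a random $C$ independent of $i$. The norm of $(P_{j+1}-P_j)U(P_{l+1}-P_l)$ is at most $[U]_{j\vee l}$. Summing over $j,l\ge0$ with polynomial weights proves \eqref{smoothing}. Taking a geometric mean with \eqref{rate} before summing gives
\begin{equation}\label{rate2}
\|(S-S^{n-1})(t,s)\|_{\LL(H^{-m},\HH)}\le C\eta_n^{1/4}(t-s)^{-1/2}.
\end{equation}

By the second bound in \eqref{rate}, the matrix elements of $S$ are continuous on $\{s\le t\}$. At the diagonal this implies strong continuity, because $S$ consists of contractions. Away from the diagonal, \eqref{smoothing} upgrades it to norm continuity in every $\LL(H^{-r},H^r)$. This proves (ii).

{\it Step 3: Truncated equations.} Apply (d) to $(u^{n+1},F^{n+1})$. By \eqref{rate} and \eqref{rate2}, replacing $S^{n-1}$ by $S$ costs at most $C\eta_n^{1/4}(t-s)^{-1/4}$. Since $\eta_n\le e^{-n-1}$, part (iii) follows. \qed

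\section{Global well-posedness and proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Fix a realisation for which $\Omega_n$ holds for all large $n$, and fix $T$. Constants may depend on both, except in Step 5.

{\it Step 1: Local theory.} By \eqref{smoothing},
\begin{equation}\label{duh}
\Big\|\int_s^tS(t,r)F_r\,dr\Big\|_{\gamma}\le C_\gamma\int_s^t(t-r)^{-1/4}\|F_r\|_{-m}\,dr\qquad\text{for every }\gamma\ge0 .
\end{equation}
Together with \eqref{lip}, the contraction principle gives a solution in $C([s,s+\delta];\HH)$ from any $u_s\in\HH$. For $s\le T$, the time $\delta$ depends only on $\nu$ and on a bound for $\|u_s\|$.

Let $u,u'$ be mild solutions that are bounded on $[0,T]$, with viscosities $\nu,\nu'$. Then \eqref{duh}, \eqref{lip} and the Cauchy--Schwarz inequality give
\[
\|u_t-u_t'\|^2\le C\big(\|u_0-u_0'\|^2+|\nu-\nu'|^2\big)+C\int_0^t\|u_r-u_r'\|^2\,dr ,
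\]
where $C$ depends on bounds for the solutions and the viscosities. Gronwall's lemma yields uniqueness and Lipschitz dependence. By \eqref{duh} and the continuity of $S$, the integral in \eqref{mild} is continuous in time with values in every $H^\gamma$. The term $S(t,0)u_0$ is continuous in $\HH$ for $t\ge0$, and in every $H^\gamma$ for $t>0$. So every mild solution has the stated regularity.

{\it Step 2: Energy inequality and global existence.} For $t>0$ the path $\NN_\nu(u_t)$ is continuous in $\HH$. Hence, as $\delta\downarrow0$,
\[
u_{t+\delta}=S(t+\delta,t)u_t+\delta\,\NN_\nu(u_t)+o(\delta)\quad\text{in }\HH .
\]
Since $S$ is a strongly continuous family of contractions, the upper right derivative of $\|u_t\|^2$ is at most $2\ip{\NN_\nu(u_t)}{u_t}=-2\nu\|u_t\|_1^2$. As $\|u_t\|^2$ is continuous, the energy inequality follows. In particular $\|u_t\|\le\|u_0\|$, and Step 1 can be iterated up to time $T$.

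{\it Step 3: The weak formulation.} Step 1 gives $\|u_t\|_\gamma\le C_\gamma t^{-1/4}$, so $F=\NN_\nu(u)\in L^1(0,T;\HH)$. Let
\[
z^n_t=S^{n-1}(t,0)u_0+\int_0^tS^{n-1}(t,r)F_r\,dr .
\]
For large $n$ we have $A_{n-1}\phi=0$, and therefore
\[
\ip{z^n_t-u_0}{\phi}=\int_0^t\ip{F_r}{\phi}\,dr+\int_0^t\ip{z^n_r}{(w_r^{\le n-1}\cdot\nabla)\phi}\,dr .
\]
By \eqref{rate}, $z^n_t\to u_t$ for each $t$, and $\|z^n-u\|_{L^1(0,T;\HH)}\le C\eta_n^{1/2}\le Ce^{-n/2}/V_n$. By (a), replacing $z^n$ by $u$ in the last integral costs $O(e^{-n/2})$. This proves \eqref{weak} and completes (i).

{\it Step 4: Leray solutions.} After division by a deterministic constant, the pairs $(u^n,\NN_{\nu_n}(u^n))$ are admissible. Put
\[
\tilde u^n_t=S(t,0)u_0+\int_0^tS(t,r)\NN_{\nu_n}(u^n_r)\,dr .
\]
By Theorem~\ref{thm:B}(iii), $e^{n/8}\|u^n-\tilde u^n\|_{L^2(0,T;H^{-m-1})}\to0$ in probability. The energy inequality gives $\|u^n\|_{L^2(0,T;H^1)}\le Cn^{1/2}$, and \eqref{smoothing} gives $\|\tilde u^n_t\|_1\le Ct^{-1/4}$. By interpolation, $u^n-\tilde u^n\to0$ in $L^2(0,T;\HH)$ in probability. As in Step 1,
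\[
\|\tilde u^n_t-u_t\|^2\le C|\nu_n-\nu|^2+C\int_0^t\big(\|\tilde u^n_r-u_r\|^2+\|u^n_r-\tilde u^n_r\|^2\big)\,dr .
\]
Gronwall's lemma proves (ii).

{\it Step 5: Weak noise.} Let $n_0\ge T$. With probability at least $1-6\cdot2^{-n_0}$ we can take $n_1=n_0$. We work on this event, where the constants below are deterministic and independent of $n_0$. The propagator $S^{n_0-1}$ is the identity on $P_{n_0}\HH$. So \eqref{rate} and the contraction property give $\|(S(t,s)-I)P_{n_0}\|\le2e^{-n_0/2}$. Thus, for $\phi$ in a bounded subset of $C^\infty$, $\|(S(t,s)-I)\phi\|$ decays faster than any power of $n_0$. By \eqref{tail} and $K_{n_0+1}=n_0+1$, we also have $\|S(t,s)\phi\|_{2m}\le Cn_0^{2m}(t-s)^{-1/2}$. Interpolation gives $\|(S(t,s)-I)\phi\|_m=o(1)\,(t-s)^{-1/4}$. Consequently
\[
\tilde U_t=S(t,0)u_0+\int_0^tS(t,r)\NN_\nu(U_r)\,dr
\]
converges to $U$ in $C([0,T];\HH)\cap L^1(0,T;H^m)$. Apply the argument of Step 2 to $u-\tilde U$, and use that $\NN_\nu(u)$ is bounded in $H^{-m}$. We obtain
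\begin{align*}
\|u_t-\tilde U_t\|^2&\le2\int_0^t\ip{\NN_\nu(u_r)-\NN_\nu(U_r)}{u_r-U_r}\,dr+o(1)\\
&\le2\|\nabla U\|_{L^\infty}\int_0^t\|u_r-U_r\|^2\,dr+o(1).
\end{align*}
Gronwall's lemma proves (iii).
\end{proof}

\section{Discussion on dissipation and other noises}

Every truncation of the noise conserves energy, but the limit does not. Indeed, let $u_0^j\rightharpoonup0$ with $\|u_0^j\|=1$. Since $S(t,0)$ is compact for $t>0$, \eqref{duh} and Gronwall's lemma give $u^j_t\to0$ in $\HH$ for every $t>0$, also when $\nu=0$. The layer $w^n$ moves energy from frequencies above $K_n$ to much higher ones, where the next layer takes it over. The regularisation therefore comes with anomalous dissipation. The pressure is essential to the mechanism, since the commutator \eqref{comm} vanishes if $\Pi$ is removed.

Two limitations concern the notion of solution. Uniqueness is proved for mild solutions, and we do not claim that \eqref{weak} alone, with no rate for the series, determines $u$. Also, Theorem~\ref{thm:C}(ii) reaches the Euler equations through a vanishing viscosity. For inviscid truncations, Theorem~\ref{thm:B}(iii) still applies, but it gives only weak convergence and does not identify the limit of $u^n\otimes u^n$.

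Finally, the scales of our noise are very widely separated, and its law is not invariant under spatial translations. It would be interesting to know whether Theorem~\ref{thm:C} holds for a homogeneous noise with a power-law spectrum, or for \eqref{fou} with symmetric commuting $M,Q$ and $H\ge\frac14$.

\end{document}
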